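\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ori}{\mathrm{Or}}
\newcommand{\Un}{\mathrm{Un}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}

\title{Logarithmic asymptotics for representable matroids\\ and order types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the matroids on $n$ labelled elements that are representable
over a field. The binary logarithm of their number is shown to be
$n^3/4-\Theta(n^2\log n)$, so Nelson's upper bound has the correct
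leading term. The same estimate holds over the reals, over each
algebraically closed field, and for realisable oriented matroids.
In rank $r$, each of these logarithms is
$r(n-r)\{\log\binom nr-O(\log n)\}$, uniformly in $r$. Together with the
classical result in fixed dimension, this gives the logarithmic
asymptotics of the number of order types in every dimension. The proof
linearises the maximal minors at an explicit singular configuration and
counts good sets of their gradients, following the approach used to
count polynomial threshold functions.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

\subsection{Definitions and main results}

Logarithms written $\log$ have base $2$. For integers $1\le r\le n-1$, put
\[
 N=\binom nr,\qquad D=r(n-r).
\]
Let $M$ be an $r\times n$ matrix of rank $r$ over a field $K$. For an
$r$-element set $R\subseteq[n]$, let $M_R$ be the submatrix on the
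columns in $R$, and put $p_R(M)=\det M_R$. The sets with $p_R(M)\ne0$
are the bases of a matroid, which is said to be \emph{representable over
$K$}. The other $r$-element sets are its \emph{non-bases}. A matroid is
\emph{sparse paving} if any two of its non-bases have symmetric
difference of size at least $4$. When $K=\R$, the signs of the numbers
$p_R(M)$, taken up to a global change of sign, form a \emph{realisable
oriented matroid}. It is \emph{uniform} if none of the signs is zero.

We consider four counts of objects of rank $r$ on $[n]$:
\begin{center}
\begin{tabular}{ll}
$\Rep_{n,r}$ & matroids representable over at least one field,\\
$\Sp^K_{n,r}$ & sparse paving matroids representable over $K$,\\
$\Ori_{n,r}$ & realisable oriented matroids,\\
$\Un_{n,r}$ & uniform realisable oriented matroids.
\end{tabular}
\end{center}
Omitting $r$ indicates the sum over all ranks. We have
$\Sp^K_{n,r}\le\Rep_{n,r}$ and $\Un_{n,r}\le\Ori_{n,r}$. By duality,
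each count is unchanged when $r$ is replaced by $n-r$.

Nelson~\cite{Nelson} proved that $\Rep_n\le2^{n^3/4}$ for $n\ge12$. The
exponent has a natural interpretation. At the middle rank, a
representation has about $n^2/4$ parameters, and each of them might be
used to make one of about $2^n$ minors vanish. Nelson's conjectures on
typical representable matroids predict that this dimension count gives
the true leading term. Our first result confirms the prediction, and
shows that real matrices already attain it.

\begin{theorem}[Logarithmic asymptotics over all ranks]\label{thm:total}
There is an absolute constant $n_0$ with the following property. Let $K$
be $\R$ or an algebraically closed field, and let $Z_n$ be any of
$\Rep_n$, $\Sp^K_n$, $\Ori_n$ and $\Un_n$. Then
\[
 \frac{n^3}4-64n^2\log n\le\log Z_n\le\frac{n^3}4-\frac15n^2\log n
 \qquad(n\ge n_0).
\]
\end{theorem}

Since $\log n!=O(n\log n)$, the estimate $n^3/4-\Theta(n^2\log n)$ also
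holds for isomorphism classes. Theorem~\ref{thm:total} follows from a
bound for each rank.

\begin{theorem}[Bounds for every rank]\label{thm:rank}
There is an absolute constant $C$ with the following property. Let $K$
be $\R$ or an algebraically closed field, and let $Z_{n,r}$ be any of
$\Rep_{n,r}$, $\Sp^K_{n,r}$, $\Ori_{n,r}$ and $\Un_{n,r}$. Then
\[
 \left(\frac N{n^{252}}\right)^{D}\le Z_{n,r}\le\left(\frac{CN}n\right)^{D}
 \qquad(1\le r\le n-1).
\]
In particular, $\log Z_{n,r}\sim r(n-r)\log\binom nr$ whenever
$\min\{r,n-r\}\to\infty$.
\end{theorem}

The lower bound is the new part of this statement. We have not tried to
optimise the constant $252$.

The \emph{order type} of $n$ labelled points in $\R^d$ records the
orientation of each $(d+1)$-tuple. Let $t_{n,d}$ count the order types
of points in general position.

\begin{corollary}[Order types in every dimension]\label{cor:order}
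As $n\to\infty$, uniformly over $2\le d\le n-4$,
\[
 \log t_{n,d}\sim d(n-d-2)\log\left(\frac1n\binom n{d+1}\right).
\]
\end{corollary}

The count is also precise enough to give information about a typical
representable matroid.

\begin{corollary}[Typical representable matroids]\label{cor:typical}
There is an absolute constant $C_1$ such that, for all sufficiently large
$n$, all but a proportion $2^{-n^2}$ of the representable matroids on
$[n]$ have the following properties.
\begin{enumerate}
\item[\textup{(i)}] The rank differs from $n/2$ by at most
$\sqrt{C_1n\log n}$.
\item[\textup{(ii)}] There are at least $n^2/4-C_1n\log n$ non-bases.
\item[\textup{(iii)}] Every field over which the matroid is representable
has more than $2^n/n^{C_1}$ elements.
\end{enumerate}
\end{corollary}

\subsection{Related work and proof strategy}

For fixed $d\ge2$, Goodman and Pollack~\cite{GP} and Alon~\cite{Alon}
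proved that
\begin{equation}\label{eq:fixed}
 \log t_{n,d}\sim d^2n\log n.
\end{equation}
Allamigeon, Chen, Gaubert and Goaoc~\cite[Appendix~A]{ACGG} correct a
cell count in the lower-bound argument of~\cite{GP}. Alon also treated
real and complex matroids, and bounded their total number by
$2^{O(n^3)}$. R\'onyai, Babai and Ganapathy~\cite{RBG} bounded the number
of zero patterns of polynomials over any one field, and
Nelson~\cite{Nelson} extended their method to all fields at once.

The earlier lower bounds known to us insert one point at a time into a
fixed configuration. With $j$ points present, the next is placed in an
arrangement of at most $\binom j{r-1}$ hyperplanes in dimension $r-1$.
For fixed $r$, this loses nothing in the leading logarithm. For
$r=\lfloor n/2\rfloor$, however,
\[
 \sum_{j=r}^{n-1}(r-1)\log\binom j{r-1}
 \sim\left(\frac14-\frac1{16\ln2}\right)n^3\approx0.16\,n^3.
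\]
To reach $n^3/4$ we prescribe about $n^2/4$ minors spread over the whole
ground set and solve the resulting non-linear equations simultaneously.
The solution must be real when $K=\R$, and no other minor may vanish
there.

Our approach comes from Anthony's logarithmic asymptotics for polynomial
threshold functions~\cite{Anthony}, which build on work of
Odlyzko~\cite{Odlyzko}, Zuev~\cite{Zuev}, and Baldi and
Vershynin~\cite{BV}. In that setting, a set of evaluation vectors is
\emph{good} if it is independent and spans no further evaluation vector.
Good sets give distinct intersections of hyperplanes, and hence many
chambers. Anthony first counts independent sets of nearly full size, and
then converts them into good sets at a small cost. We follow this plan
with the gradients of the minors in place of the evaluation vectors.

Three ingredients are needed to do so. The first is a matrix at which
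many minors vanish. We use two rational normal curves tangent at a point,
so that a minor vanishes when two subset sums agree. Encoding sums by
dependences on a curve is classical; see, for example,
Erickson~\cite{Erickson}. Families of sets with a prescribed sum are the
source of the Graham--Sloane codes~\cite{GS}.

The second ingredient is a count of independent gradients. We show that
their main components have many bases, because every ball of radius one
in the Johnson graph gives a basis.

The third replaces the deletion lemma of~\cite{Anthony}. That lemma
requires all dependent sets to be large, whereas our main components have
dependences of size six. We instead attach a short random tag to each
member of an independent set, using the second curve.

Section~\ref{sec:gradients} reduces the lower bounds to a count of good
sets. Section~\ref{sec:blocks} carries out the count and proves
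Theorem~\ref{thm:rank}. Section~\ref{sec:deduction} deduces
Theorem~\ref{thm:total} and the corollaries. The appendices supply the
tags and the upper bounds.

\section{Gradient vectors and counting}\label{sec:gradients}

\subsection{The leading term of a minor}

Fix an $r\times n$ matrix $M$ of rank $r$ over $K$. For each $r$-element
set $R$, put
\[
 \cH_R=\{h\in K^r:h^{\mathrm T}M_R=0\},\qquad
 \cC_R=\{c\in K^n:Mc=0,\ c_v=0\text{ for }v\notin R\}.
\]
These spaces have the same dimension $\nu_R$, the corank of $M_R$. We
identify an $r\times n$ matrix $E$ with the linear functional on
$K^r\otimes K^n$ given by $\langle E,h\otimes c\rangle=h^{\mathrm T}Ec$.
Choose bases $(h_i)$ of $\cH_R$ and $(c_j)$ of $\cC_R$, and define
\[
 \delta_R(E)=\det\bigl(h_i^{\mathrm T}Ec_j\bigr)_{i,j\le\nu_R},
\]
with the value $1$ if $\nu_R=0$. There is a constant $\kappa_R\ne0$ such
that every power series $M(\tau)=M+\tau E+O(\tau^2)$ satisfies
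\begin{equation}\label{eq:leading}
 p_R(M(\tau))=\kappa_R\,\delta_R(E)\,\tau^{\nu_R}+O(\tau^{\nu_R+1}).
\end{equation}
Indeed, after fixed invertible row and column operations, $M(\tau)_R$
has the block form
\[
 \begin{pmatrix}
 I+O(\tau)&O(\tau)\\
 O(\tau)&\tau\,(h_i^{\mathrm T}Ec_j)_{i,j}+O(\tau^2)
 \end{pmatrix},
\]
and \eqref{eq:leading} follows by taking the Schur complement.

When $\nu_R=1$, we call $G_R=h_1\otimes c_1$ the \emph{gradient vector}
of $R$. By \eqref{eq:leading}, the derivative of $p_R$ at $M$ in the
direction $E$ is $\kappa_R\langle E,G_R\rangle$.

\subsection{From good sets to matroids}

Let $U$ be a family of $r$-element sets, each of corank one. Call $U$
\emph{good} if the vectors $G_R$ with $R\in U$ are linearly independent
and
\begin{equation}\label{eq:good}
 \Span\{G_{R'}:R'\in U\}\cap(\cH_R\otimes\cC_R)=\{0\}
 \qquad\text{for every }R\notin U.
\end{equation}
For $\nu_R=1$, this says that $G_R$ lies outside the span, as in the
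definition used in~\cite{BV,Anthony}. The condition for $\nu_R\ge2$ takes
care of minors whose derivative vanishes at $M$.

\begin{lemma}[Realising a good set]\label{lem:lift}
\leavevmode
\begin{enumerate}
\item[\textup{(i)}] If $K$ is $\R$ or algebraically closed, every good set
is the family of non-bases of a matroid of rank $r$ representable
over $K$.
\item[\textup{(ii)}] If $K=\R$, then $\Un_{n,r}$ is at least half the
number of good sets.
\end{enumerate}
\end{lemma}

\begin{proof}
For part~(i), let $U$ be good, and let $U^\perp$ be the space of matrices
that annihilate every $G_R$ with $R\in U$. Suppose $R\notin U$. By
\eqref{eq:good}, every linear functional on $\cH_R\otimes\cC_R$ is the
restriction of a member of $U^\perp$. Hence $\delta_R$ is a non-zero
polynomial on $U^\perp$. As $K$ is infinite, a single $E\in U^\perp$
satisfies $\delta_R(E)\ne0$ for all $R\notin U$.

By independence, there are matrices $E_R$, for $R\in U$, dual to the
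vectors $G_R$. Consider the equations
\[
 p_R\Bigl(M+\tau E+\sum_{R'\in U}z_{R'}E_{R'}\Bigr)=0\qquad(R\in U).
\]
They hold at $\tau=0$, $z=0$. At this point their Jacobian with respect
to $z$ is diagonal with entries $\kappa_R\ne0$, and their derivatives
with respect to $\tau$ vanish. The formal implicit function theorem
therefore gives a power series solution $z(\tau)=O(\tau^2)$. The
resulting matrix $M(\tau)=M+\tau E+O(\tau^2)$ has $p_R(M(\tau))=0$ for
$R\in U$. By \eqref{eq:leading}, $p_R(M(\tau))\ne0$ for $R\notin U$.

If $K=\R$, the series converges near zero by the analytic implicit
function theorem, and any sufficiently small $\tau>0$ gives the required
matrix. If $K$ is algebraically closed, consider the polynomial system
\[
 p_R=0\quad(R\in U),\qquad w\prod_{R\notin U}p_R=1,
\]
in the matrix entries and one further variable $w$. It has a solution in
$K((\tau))$, so the Nullstellensatz gives a solution in $K$.

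For part~(ii), consider the central arrangement of the hyperplanes
$\{E:\langle E,G_R\rangle=0\}$ with $\nu_R=1$. A good set is determined by
the span of its gradient vectors, so distinct good sets $U$ give distinct
intersections $U^\perp$. A real central arrangement has at least as many
chambers as distinct intersections of its hyperplanes (Zuev~\cite{Zuev};
a proof is given in~\cite[Section~2.2]{Anthony}).

Choose $E$ in a chamber. For small $\tau>0$ and every $R$ of corank one,
$p_R(M+\tau E)$ has the sign of $\kappa_R\langle E,G_R\rangle$. A further
small perturbation keeps these signs and makes all maximal minors
non-zero. Thus distinct chambers give distinct sign vectors without
zeros. Each oriented matroid accounts for two sign vectors.
\end{proof}

\subsection{Estimates for the upper bound}

The lower bounds will be compared with the following estimate.

\begin{lemma}[Upper bounds]\label{lem:upper}
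There is an absolute constant $C$ such that $\Rep_{n,r}$ and
$\Ori_{n,r}$ are at most $(CN/n)^D$ for all $1\le r\le n-1$.
\end{lemma}

This follows from Warren's theorem~\cite{Warren} and the argument
of~\cite{RBG,Nelson}. Appendix~\ref{app:upper} gives the details, since we
need the dependence on $r$.

\section{Counts for a matrix with two blocks}\label{sec:blocks}

In this section we prove Theorem~\ref{thm:rank}. For a finite set
$S\subseteq K$, write
\[
 P_S(x)=\prod_{u\in S}(x-u),\qquad \sigma(S)=\sum_{u\in S}u.
\]
The coefficient of $x^i$ in a polynomial $f$ is denoted by $f_i$.

\subsection{The matrix and its singular minors}\label{sec:matrix}

Let $a,b,k\ge1$ be integers, and let $X,Y\subseteq K$ satisfy $|X|=a+b$
and $|Y|>k$. We take the formal disjoint union $X\sqcup Y$ as the ground
set, and put $n=|X|+|Y|$ and $r=a+k$. A subset of the ground set is
written $S\sqcup T$, with $S\subseteq X$ and $T\subseteq Y$.

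The space of pairs of polynomials
\[
 \mathcal E=\{(f,g):\deg f\le a,\ \deg g\le k,\
 f_a=g_k,\ f_{a-1}=g_{k-1}\}
\]
has dimension $r$, and we identify it with $K^r$. Define $M$ by requiring
that, for $h=(f,g)$, the vector $h^{\mathrm T}M$ has entry $f(u)$ at
$u\in X$ and entry $g(v)$ at $v\in Y$. Since $|X|>a$ and $|Y|>k$, this
matrix has rank $r$.

We use two linear maps on $\mathcal E\otimes K^n$, given by
\[
 \pi_1\bigl((f,g)\otimes c\bigr)=f\otimes c|_X,\qquad
 \pi_2\bigl((f,g)\otimes c\bigr)=g\otimes c|_X.
\]
A polynomial $q(y)$ of degree at most $b$ is identified with the vector
$(q(u)/P_X'(u))_{u\in X}$. This identification is linear, and it is
injective because $|X|>b$. It allows us to write $f\otimes q$ as
$f(x)q(y)$.

\begin{lemma}[The singular minors]\label{lem:singular}
Let $R=S\sqcup T$ have $r$ elements.
\begin{enumerate}
\item[\textup{(i)}] If $|S|\ne a$, then $\pi_1$ vanishes on
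$\cH_R\otimes\cC_R$.
\item[\textup{(ii)}] If $|S|=a$ and $\sigma(S)\ne\sigma(T)$, then $\nu_R=0$.
\item[\textup{(iii)}] If $|S|=a$ and $\sigma(S)=\sigma(T)$, then
$\nu_R=1$, and $G_R$ can be normalised so that
\[
 \pi_1G_R=P_S(x)P_{X\setminus S}(y),\qquad
 \pi_2G_R=P_T(x)P_{X\setminus S}(y).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $|S|>a$, every $(f,g)\in\cH_R$ has $f=0$. If $|S|<a$, the pairs
$(f,0)$ with $\deg f\le a-2$ belong to $\mathcal E$ and take arbitrary
values on $S$. Every $c\in\cC_R$ is orthogonal to these evaluations, so
$c|_X=0$. This proves~(i).

Now let $|S|=a$, so that $|T|=k$. A member of $\cH_R$ has the form
$(\alpha P_S,\alpha'P_T)$. The equations defining $\mathcal E$ become
$\alpha=\alpha'$ and $\alpha\sigma(S)=\alpha\sigma(T)$. This proves~(ii),
and shows in case~(iii) that $\cH_R$ is spanned by $(P_S,P_T)$.

It remains to find $\cC_R$. If $\deg f\le a$, then $f-f_aP_S$ has degree
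less than $a$ and agrees with $f$ on $S$. Comparing coefficients of
$x^{a-1}$ in Lagrange's formula gives
\[
 \sum_{u\in S}\frac{f(u)}{P_S'(u)}=f_{a-1}+\sigma(S)f_a.
\]
Likewise $\sum_{v\in T}g(v)/P_T'(v)=g_{k-1}+\sigma(T)g_k$. In case~(iii),
the right-hand sides agree for all $(f,g)\in\mathcal E$. Hence $\cC_R$ is
spanned by the vector $c$ with entries $1/P_S'(u)$ on $S$, entries
$-1/P_T'(v)$ on $T$, and zeros elsewhere.

For $u\in S$, we have $P_X'(u)=P_S'(u)P_{X\setminus S}(u)$. Thus
$c_u=P_{X\setminus S}(u)/P_X'(u)$ for every $u\in X$, both sides being
zero outside $S$. So $c|_X$ is identified with $P_{X\setminus S}(y)$, and
$G_R=(P_S,P_T)\otimes c$ has the stated images.
\end{proof}

\subsection{A count of independent sets}

For an $a$-element set $S\subseteq X$, put
$F_S(x,y)=P_S(x)P_{X\setminus S}(y)$. Let $V$ be the span of these
polynomials, and put
\[
 m=ab+1,\qquad N_X=\binom{a+b}a.
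\]

\begin{lemma}[Many bases]\label{lem:bases}
The space $V$ has dimension $m$. At least $(N_X/m)^m$ families
$\{S_1,\ldots,S_m\}$ of $a$-element subsets of $X$ give a basis
$F_{S_1},\ldots,F_{S_m}$ of $V$.
\end{lemma}

\begin{proof}
Let $V_0$ consist of the polynomials $(x-y)Q(x,y)$ with $\deg_xQ<a$ and
$\deg_yQ<b$. It has dimension $ab$. Every $F_S$ satisfies
$F_S(z,z)=P_X(z)$. Thus no $F_S$ belongs to $V_0$, while the difference
of any two does.

Fix $S$. For $u\in S$ and $v\in X\setminus S$, the identity
$(x-v)(y-u)-(x-u)(y-v)=(v-u)(x-y)$ gives
\[
 F_{(S\setminus\{u\})\cup\{v\}}-F_S
 =(v-u)(x-y)\,P_{S\setminus\{u\}}(x)\,P_{X\setminus(S\cup\{v\})}(y).
\]
Up to non-zero scalars, the polynomials $P_{S\setminus\{u\}}$ are the
Lagrange basis for degrees less than $a$. Similarly, the polynomials
$P_{X\setminus(S\cup\{v\})}$ form a basis for degrees less than $b$. The
$ab$ differences therefore form a basis of $V_0$.

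Define the \emph{ball} about $S$ to consist of $S$ and the $ab$ sets
obtained from it by one exchange. We have shown that $\dim V=m$, and that
every ball gives a basis of $V$.

Let $V'\subseteq V$ have dimension $j$. Each of the $N_X$ balls contains
at least $m-j$ sets $S$ with $F_S\notin V'$, and each set belongs to
exactly $m$ balls. So at least $N_X(m-j)/m$ sets satisfy $F_S\notin V'$.
Choosing basis vectors successively gives at least
\[
 \prod_{j=0}^{m-1}\frac{N_X(m-j)}m=m!\left(\frac{N_X}m\right)^m
\]
ordered bases. Dividing by $m!$ completes the proof.
\end{proof}

\subsection{Tagging an independent set}

A \emph{tag} for $S\subseteq X$ is a $k$-element set $T\subseteq Y$ with
$\sigma(T)=\sigma(S)$. Attaching tags to a basis from
Lemma~\ref{lem:bases} produces independent gradient vectors. If another
gradient vector lies in their span, its image under $\pi_1$ determines
the coefficients. Its image under $\pi_2$ then imposes an equation on the
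tags. We will show that random tags are unlikely to satisfy any of these
equations. The next lemma controls how many equations there are.

\begin{lemma}[Split polynomials in a subspace]\label{lem:split}
A space $W$ of polynomials of degree at most $b$, with $\dim W=\rho\ge1$,
contains $P_I$ for at most $n^{\rho-1}$ sets $I\subseteq X$ of size $b$.
\end{lemma}

\begin{proof}
Suppose $P_I\in W$. On $W$, the evaluations at the points of $I$ have
common kernel $KP_I$. Some $\rho-1$ of these evaluations have the same
common kernel. The corresponding points determine the monic polynomial
$P_I$, and hence $I$.
\end{proof}

\begin{lemma}[Random tags give good sets]\label{lem:tagging}
Suppose that every $a$-element subset of $X$ has at least $n^6$ tags. Let
$F_{S_1},\ldots,F_{S_m}$ be a basis of $V$. Choose a tag $T_j$ for each
$S_j$, uniformly and independently, and put $R_j=S_j\sqcup T_j$. Then
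$U=\{R_1,\ldots,R_m\}$ is good with probability at least $1/2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:singular}(iii), $\pi_1G_{R_j}=F_{S_j}$. So the vectors
$G_{R_j}$ are independent, and $\pi_1$ is injective on their span. Parts
(i) and~(ii) of that lemma now give \eqref{eq:good}, except possibly for
sets $R=S\sqcup T\notin U$ with $|S|=a$ and $\sigma(S)=\sigma(T)$.

For such a set, failure of \eqref{eq:good} means that
$G_R=\sum_j\lambda_jG_{R_j}$ for some scalars $\lambda_j$. Applying
$\pi_1$ and $\pi_2$ gives
\begin{align}
 P_S(x)P_{X\setminus S}(y)
 &=\sum_j\lambda_jP_{S_j}(x)P_{X\setminus S_j}(y),\label{eq:first}\\
 P_T(x)P_{X\setminus S}(y)
 &=\sum_j\lambda_jP_{T_j}(x)P_{X\setminus S_j}(y).\label{eq:second}
\end{align}
For each $S$, equation~\eqref{eq:first} has exactly one solution
$(\lambda_j)$, and this solution does not depend on the tags. If $S=S_i$,
it is the $i$th unit vector. Then \eqref{eq:second} gives $T=T_i$,
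contrary to $R\notin U$.

Now fix $S\notin\{S_1,\ldots,S_m\}$, and put
\[
 W_S=\Span\{P_{X\setminus S_j}:\lambda_j\ne0\},\qquad \rho=\dim W_S.
\]
The coefficient of $x^a$ in \eqref{eq:first} shows that
$P_{X\setminus S}\in W_S$. Thus $W_S$ contains two distinct monic
polynomials of degree $b$, and $\rho\ge2$. Let $w_j$ be the image of
$P_{X\setminus S_j}$ in the quotient $W_S/KP_{X\setminus S}$, for each $j$
with $\lambda_j\ne0$. If \eqref{eq:second} holds for any $T$, then
\begin{equation}\label{eq:quotient}
 \sum_{j:\lambda_j\ne0}\lambda_j\,P_{T_j}\otimes w_j=0.
\end{equation}
Choose $\rho-1$ indices whose vectors $w_j$ form a basis of the quotient,
and condition on all the other tags. Equation~\eqref{eq:quotient} then
determines $P_{T_j}$, and hence $T_j$, at each chosen index. Its
probability is therefore at most $n^{-6(\rho-1)}$.

For a given $\rho$, there are at most $m^\rho$ possible spaces $W_S$,
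since each is spanned by $\rho$ of the polynomials $P_{X\setminus S_j}$.
By Lemma~\ref{lem:split}, each space arises from at most $n^{\rho-1}$
sets $S$. Since $m\le n^2/2$, the probability that $U$ is not good is at
most
\[
 \sum_{\rho\ge2}m^\rho n^{\rho-1}n^{-6(\rho-1)}
 \le\frac{n^2}2\sum_{i\ge1}\left(\frac1{2n^3}\right)^i
 \le\frac1{2n}\le\frac12.\qedhere
\]
\end{proof}

The hypothesis on tags can be met with a small second block.

\begin{lemma}[A supply of tags]\label{lem:tags}
Let $K$ be an infinite field. Let $n\ge2$ and $\beta,L\ge1$ be integers
with $\beta L\ge6\log n$. There are sets $X_0,Y\subseteq K$, with
$|X_0|=n$ and $|Y|=3L2^\beta$, such that, for every $S\subseteq X_0$, at
least $n^6$ sets $T\subseteq Y$ of size $3L$ satisfy
$\sigma(T)=\sigma(S)$.
\end{lemma}

The proof uses expansions in base $2^\beta$ and is given in
Appendix~\ref{app:tags}.

\subsection{Completion of the proof of Theorem~\ref{thm:rank}}

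\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Lemma~\ref{lem:upper} gives the upper bounds. It remains to bound
$\Sp^K_{n,r}$ and $\Un_{n,r}$ from below, and by duality we may assume
$r\le n/2$. Put
\[
 \beta=\lfloor\log(n/r)\rfloor,\qquad
 L=\left\lceil\frac{6\log n}\beta\right\rceil,\qquad
 \eta=\frac{3L}r.
\]
Then $1\le\beta\le\log n$ and $6\log n\le\beta L\le7\log n$. Also,
$\log N\le r\log(en/r)\le4r\beta$. Consequently,
\begin{equation}\label{eq:eta}
 \eta\log N\le12\beta L\le84\log n.
\end{equation}
If $\eta\ge1$, then $N\le n^{84}$. The required lower bound is then less
than $1$, and a generic matrix shows that both counts are at least $1$.
We therefore suppose that $\eta<1$.

Take $X_0$ and $Y$ from Lemma~\ref{lem:tags}, and set
\[
 k=3L,\qquad a=r-3L,\qquad b=n-r-3L(2^\beta-1).
\]
Since $2^\beta-1\le(n-r)/r$, we have
\begin{equation}\label{eq:ab}
 a=(1-\eta)r>0,\qquad b\ge(1-\eta)(n-r)>0.
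\end{equation}
Choose $X\subseteq X_0$ of size $a+b=n-|Y|$, and form the matrix of
Subsection~\ref{sec:matrix}. A tagged family determines both its
underlying basis and its tags. Lemmas~\ref{lem:bases}
and~\ref{lem:tagging} therefore give at least
\[
 \frac12\left(\frac{n^6N_X}m\right)^m
\]
distinct good sets. By Lemma~\ref{lem:lift}(i), each is the family of
non-bases of a matroid representable over $K$.

These matroids are sparse paving. Indeed, the sets $S_j$ in one family
are distinct. If two of them differ by a single exchange, then their sums
differ, and so their tags differ. In every case
$|R_i\mathbin{\triangle}R_j|\ge4$ for $i\ne j$.

Using also Lemma~\ref{lem:lift}(ii) with $K=\R$, and the inequality
$n^6\ge4m(n+1)$, we obtain
\begin{equation}\label{eq:count}
 \min\{\Sp^K_{n,r},\Un_{n,r}\}
 \ge\frac14\left(\frac{n^6N_X}m\right)^m
 \ge\bigl((n+1)N_X\bigr)^m.
\end{equation}

To compare $N_X$ with $N$, put
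$\Psi(s,t)=s\log(1+t/s)+t\log(1+s/t)$ for $s,t>0$. This function is
homogeneous of degree one and increasing in each variable. For positive
integers, the standard entropy bounds are
\[
 \frac{2^{\Psi(s,t)}}{s+t+1}\le\binom{s+t}s\le2^{\Psi(s,t)}.
\]
By \eqref{eq:ab}, it follows that
\[
 \log\bigl((n+1)N_X\bigr)\ge\Psi(a,b)
 \ge(1-\eta)\Psi(r,n-r)\ge(1-\eta)\log N,
\]
and that $m\ge(1-\eta)^2D$. The logarithm of the right-hand side of
\eqref{eq:count} is thus at least
\[
 (1-\eta)^3D\log N\ge D(\log N-3\eta\log N)\ge D(\log N-252\log n),
\]
where the last step uses \eqref{eq:eta}. This is the required lower bound.

Finally, $\log N/\log n\to\infty$ when $\min\{r,n-r\}\to\infty$, which
gives the asymptotic assertion.
\end{proof}

\section{Deduction of the all-rank theorem and the corollaries}
\label{sec:deduction}

\begin{proof}[Proof of Theorem~\ref{thm:total}]
At $r=\lfloor n/2\rfloor$, we have $D\ge(n^2-1)/4$ and $N\ge2^n/(n+1)$.
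For large $n$, Theorem~\ref{thm:rank} gives
\[
 \log Z_n\ge\frac{n^2-1}4\{n-\log(n+1)-252\log n\}
 \ge\frac{n^3}4-64n^2\log n.
\]
For every rank, $D\le n^2/4$ and $N\le2^n$. Ranks $0$ and $n$ contribute
one object each. Hence, for large $n$,
\[
 \log Z_n\le\log(n+1)+\frac{n^2}4(n-\log n+\log C)
 \le\frac{n^3}4-\frac15n^2\log n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Put $r=d+1$. An order type is the sign vector of the maximal minors of a
matrix whose first row consists of ones, so $t_{n,d}\le2\Un_{n,r}$.
Conversely, take a real matrix with no zero maximal minor. Row operations
of positive determinant make all entries of its first row non-zero, and
we may then divide each column by its first entry. The resulting order
type and the signs of the $n$ divisors determine the original signs. Thus
$\Un_{n,r}\le2^nt_{n,d}$, and
\[
 \log t_{n,d}=\log\Un_{n,r}+O(n).
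\]
It suffices to prove that $\log\Un_{n,r}\sim(r-1)(n-r-1)\log(N/n)$ along
every sequence with $3\le r\le n-3$, since the right-hand side grows
faster than $n$. Both sides are invariant under duality. After passing to
a subsequence, we may assume that $r\le n/2$ and that $r$ is either
constant or tends to infinity. The first case is \eqref{eq:fixed}, and
the second follows from Theorem~\ref{thm:rank}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typical}]
We bound the number of matroids that fail each property. For large $n$,
Lemma~\ref{lem:upper} gives
\[
 \log\Rep_{n,r}\le nD=\frac{n^3}4-n\left(r-\frac n2\right)^2.
\]
The number of matroids with at most $s$ non-bases is at most
$(n+1)2^{ns}$. A matroid representable over a field of order at most $q$
is specified by the field, a basis, and at most $n^2/4$ matrix entries.
There are therefore at most $q\,2^nq^{n^2/4}$ such matroids.

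With the thresholds in (i)--(iii), each of the three exceptional classes
has logarithmic size at most $n^3/4-(C_1/4)n^2\log n+O(n)$. Taking
$C_1=260$ and comparing with Theorem~\ref{thm:total} proves the result.
\end{proof}

\section{Conclusions and open questions}

Theorem~\ref{thm:total} determines the leading term in the logarithm of
the number of representable matroids, and the order of the second term.
Theorem~\ref{thm:rank} shows that, in every rank, the algebraic upper
bounds are attained up to a factor polynomial in $n$ for each parameter.

The coefficient of $n^2\log n$ is not determined here, and it could be
different for oriented and unoriented matroids. Nor do we prove Nelson's
finer conjectures on the structure of almost all representable matroids.
In particular, is a uniformly chosen family of $(1-\varepsilon)n^2/4$
sets of size $\lfloor n/2\rfloor$ the family of non-bases of a complex
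matroid, with probability tending to one? Our construction realises at
least a proportion $2^{-O(n^2\log n)}$ of the families of a suitable size
$n^2/4-O(n\log n)$, but each of its non-bases has to satisfy a sum
condition.

The number of matroids representable over $\mathbb Q$ is also left open.
Our base matrix is rational, and uniform realisable oriented matroids
have rational realisations. However, the solutions supplied by
Lemma~\ref{lem:lift}(i) need not be rational.

\appendix

\section{Construction of the tags}\label{app:tags}

\begin{proof}[Proof of Lemma~\ref{lem:tags}]
We first find $X_0$ and a list of at most $4\log n$ elements of $K$ such
that every $\sigma(S)$ with $S\subseteq X_0$ is the sum of a sublist.

If the characteristic is zero or at least $n$, take
$X_0=\{0,1,\ldots,n-1\}$. The sums are images of non-negative integers
less than $n^2$, so the powers $2^i$ with $0\le i<\lceil2\log n\rceil$
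suffice.

If the characteristic is $p$ with $0<p<n$, let $s$ be least with
$p^s\ge n$. Then $p^s<n^2$. Choose $\theta_1,\ldots,\theta_s\in K$
linearly independent over $\mathbb F_p$, and take $X_0$ to be any $n$
elements of their $\mathbb F_p$-span. The elements $2^i\theta_j$, with
$0\le i<\lceil\log p\rceil$ and $1\le j\le s$, form a suitable list. Its
length is at most $2s\log p<4\log n$.

Divide the list into $L$ groups of at most $\beta$ elements, allowing
empty groups. For $1\le i\le L$, choose a set $A_i\subseteq K$ of size
$2^\beta$ containing all the sublist sums of the $i$th group. Then every
$\sigma(S)$ lies in $A_1+\cdots+A_L$. Put $A_{L+i}=A_i$ and
$A_{2L+i}=-A_i$. Any choice from $A_{L+i}$ can be cancelled by a choice
from $A_{2L+i}$. Thus each $\sigma(S)$ is the sum of the entries of at
least $2^{\beta L}\ge n^6$ members of $A_1\times\cdots\times A_{3L}$.

Finally, choose $o_1,\ldots,o_{3L}\in K$ with sum zero such that the
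translates $o_i+A_i$ are pairwise disjoint. This is possible because each
difference $o_i-o_j$ has only finitely many forbidden values, it is
non-constant on the hyperplane $\sum_io_i=0$ since $3L\ge3$, and $K$ is
infinite. Let $Y$ be the union of the translates. Each tuple counted
above gives a different set $T\subseteq Y$, with one element in each
translate and with $\sigma(T)=\sigma(S)$.
\end{proof}

\section{Proof of the upper bounds}\label{app:upper}

\begin{proof}[Proof of Lemma~\ref{lem:upper}]
Assume $r\le n/2$. We have $N\ge n$, $N\ge D\ge n-1$ and $rN/D\le2N/n$.
In particular, factors of size $2^{O(n)}$ can be absorbed into $C^D$.

At the cost of a factor $N$, fix a basis and normalise its columns to the
identity. Each $p_R$ is then a polynomial of degree at most $r$ in the
remaining $D$ entries. Its coefficients are integers whose absolute
values sum to at most $r!$.

Warren's theorem~\cite{Warren} states that $s\ge D$ real polynomials of
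degree at most $r$ in $D$ variables have at most $(4ers/D)^D$ sign
patterns without zeros. Apply it to the $2N$ polynomials
$p_R\pm\varepsilon$, with $\varepsilon>0$ sufficiently small. This bounds
the number of sign patterns of the minors, with zeros allowed, by
$(8erN/D)^D\le(16eN/n)^D$. The bound for $\Ori_{n,r}$ follows.

For $\Rep_{n,r}$ we follow~\cite{RBG,Nelson}. List the representable
matroids having the fixed basis, in non-increasing order of their numbers
of bases. Let $\Phi_i$ be the product of the integer polynomials $p_R$
over the bases of the $i$th matroid. If $j<i$, the $j$th matroid has a
basis that is a non-basis of the $i$th. At a representation of the $i$th
matroid, over any field, we therefore have $\Phi_i\ne0$ and $\Phi_j=0$
for all $j<i$. So $\Phi_i$ is not an integer linear combination of its
predecessors.

The coefficient vectors of the $\Phi_i$ lie in $\mathbb Z^B$, where
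$B=\binom{rN+D}D$, and have Euclidean length at most $\Gamma=(r!)^N$.
Their initial segments generate a strictly increasing chain of lattices,
beginning with the zero lattice, whose covolume is $1$. At most $B$ steps
increase the rank, and each multiplies the covolume by at most $\Gamma$.
Every other step divides the covolume by at least $2$. An integer lattice
has covolume at least $1$ in its span, so the list has at most
$B(1+\log\Gamma)$ members. Finally,
\[
 B\le\left(e+\frac{erN}D\right)^D\le\left(\frac{3eN}n\right)^D,
 \qquad 1+\log\Gamma=2^{O(n)}.\qedhere
\]
\end{proof}

\end{document}
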